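\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathbf{e}}
\newcommand{\fA}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\bV}{\overline{V}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\expect}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Stabilization of the Hydrogen Atom\\ in Superintense Laser Fields}
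\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the photo-ionization of a one-electron atom by a linearly polarized
monochromatic field whose intensity $I$ tends to infinity at a fixed, arbitrary
frequency $\omega$. The atom starts in the ground state of the time-averaged
Kramers--Henneberger Hamiltonian. We prove that it decays exponentially, with an
error that is small uniformly for all times, and that the ionization rate
\emph{tends to zero} like $I^{-1}\log I$. The constant in this law is
determined. This establishes the adiabatic stabilization predicted by Gavrila
and his collaborators, for the Coulomb potential in three dimensions and without
any high-frequency assumption. We also show that, in the same limit, the
photo-electron leaves with energy $n\omega$ with the universal probability
$6/(\pi n)^2$.
\end{abstract}

\section{Introduction}

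In the ordinary photoelectric effect, more light ionizes more atoms. Griesemer
and Zenk \cite{GZ} proved this for weak radiation in non-relativistic QED. To
leading order in the fine-structure constant, they found the ionization
probability to be additive in the incident photons and given by the golden rule
in dipole approximation. They set aside the regime of very strong laser fields,
where the opposite behavior has been predicted. According to Gavrila and his
collaborators \cite{GK,PWGM,PG,Gav}, the lifetime of an atom in a field of fixed
frequency eventually \emph{grows} with the intensity, and does so without bound.
This phenomenon is called adiabatic, or quasistationary, stabilization. The
prediction rests on the first terms of a formal high-frequency expansion and on
numerical work, while the rigorous results on strong pulses
\cite{FKS1,FKS2,FFS} were taken as evidence against stabilization. In the
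present paper we prove that adiabatic stabilization occurs in hydrogen at every
frequency, and we find the asymptotic form of the lifetime.

We use the units of \cite{GZ}, in which the atomic Hamiltonian is $p^2-Z/|x|$ on
$L^2(\R^3)$, with $p=-i\nabla$ and $Z>0$. In a classical monochromatic field,
and in dipole approximation, the Hamiltonian is
$$
  (p+\fA(t))^2-\frac{Z}{|x|},\qquad
  \fA(t)=\tfrac12a\omega\sin(\omega t)\,\fe,\qquad \fe=(1,0,0).
$$
Here $a$ is the amplitude with which a free electron oscillates in the field.
The electric field has amplitude $a\omega^2/2$, so the intensity is
proportional to $a^2$ when $\omega$ is fixed. A time-dependent translation and a
change of phase \cite{Hen} lead to the equivalent Hamiltonian
\begin{equation}\label{ham}
  H(t)=p^2+V(t,x),\qquad V(t,x)=-\frac{Z}{|x-a\cos(\omega t)\fe|},
\end{equation}
in which the nucleus oscillates and the electron is otherwise free. Let $U(t,s)$
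be the propagator of \eqref{ham}.

The time average $\bV$ of $V$ is the potential of a charge spread over the
segment $[-a,a]\fe$ and accumulating at its ends. The operator
$$
  H_a=p^2+\bV
$$
is the Kramers--Henneberger Hamiltonian. We write $E_a$ for its lowest
eigenvalue and $\ph_a>0$ for the normalized eigenfunction. For large $a$, the
function $\ph_a$ consists of two lobes at $\pm a\fe$, each of size
$$
  L=(2\pi^2a/Z^2)^{1/3}.
$$
In units of $L$, each lobe is governed by the parameter-free operator
\begin{equation}\label{limit}
  \fh=-\Delta-W,\qquad W(y)=\int_0^\infty\frac{ds}{\sqrt s\,|y-s\fe|}.
\end{equation}
Let $e_0<0$ be the lowest eigenvalue of $\fh$ and $\phi$ its positive normalized
eigenfunction. Then $\phi$ is continuous, $\phi(0)>0$, and $L^2E_a\to e_0$; see
Proposition~\ref{pA}.

We follow the state
$$
  \psi_t:=U(t_0+t,t_0)\ph_a,\qquad t\ge0,
$$
under the exact dynamics. The initial time $t_0$ is arbitrary, and all estimates
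are uniform in it. Throughout, $Z>0$ and $\omega>0$ are fixed and $a\to\infty$.
Our main result is the following decay law.

\begin{theorem}\label{thm1}
For all sufficiently large $a$ there are real numbers
$\lambda_a=E_a+\cO(a^{-4/3})$ and
\begin{equation}\label{rate}
  \Gamma_a=\frac{Z^4\phi(0)^2}{9\,\omega^2}\,\frac{\log a}{a^2}\,\big(1+o(1)\big)
\end{equation}
such that
\begin{equation}\label{decay}
  \sup_{t\ge0}\Big|\sprod{\ph_a}{\psi_t}-e^{-i\lambda_at-\Gamma_at/2}\Big|
  \le\frac{C}{\log a}.
\end{equation}
\end{theorem}

Thus the lifetime is of order $a^2/\log a$. It is long compared with the period
of the field, and also compared with the orbital time $|E_a|^{-1}\sim a^{2/3}$
of the bound electron. The next theorem shows that $\Gamma_a$ is a rate of
\emph{ionization}: the probability lost by $\ph_a$ is found far from the segment
on which the nucleus moves.

\begin{theorem}\label{thm2}
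Uniformly for $t\ge0$ and $2a\le R\le a^{5/4}$,
$$
  \frac{\omega}{2\pi}\int_t^{t+2\pi/\omega}\|\one_{\{|x|\le R\}}\psi_s\|^2\,ds
  =e^{-\Gamma_at}+o(1).
$$
\end{theorem}

The third theorem gives the energy distribution of the photo-electrons. In it,
the limit of large times is taken first, in the sense of Abel.

\begin{theorem}\label{thm3}
For every $G\in C_0^\infty((0,\infty))$,
$$
  \lim_{a\to\infty}\ \limsup_{\eta\searrow0}\
  \Bigg|2\eta\int_0^\infty e^{-2\eta t}\sprod{\psi_t}{G(p^2)\psi_t}\,dt
  -\frac{6}{\pi^2}\sum_{n=1}^\infty\frac{G(n\omega)}{n^2}\Bigg|=0 .
$$
\end{theorem}

This is Einstein's relation for the absorption of $n$ photons, with a binding
energy that has gone to zero. The weights $6/(\pi n)^2$ add up to one and depend
on neither $Z$ nor $\omega$.

On a formal level, \eqref{rate} can be understood as follows. To absorb a photon
the electron must receive a momentum of order one, which requires a close
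collision with the nucleus. At distance $s$ from a turning point, the squared
speed of the nucleus is of order $as$, and Rutherford's cross section is
inversely proportional to it. The electron density in a lobe is of order
$L^{-3}\sim a^{-1}$. This suggests a rate of order
$a^{-1}\int_1^L(as)^{-1}ds\sim a^{-2}\log a$. The factor $|k|^{-4}$ in
Rutherford's formula, at $k^2=n\omega$, accounts for the weights $n^{-2}$.

To prove this one must control the dynamics for times of order $a^2$ and longer,
although $V-\bV$ is neither small nor bounded. One must also exclude that the
emitted electron is brought back by the long-range force, or is reabsorbed at
the other lobe. Two observations make this possible. First, the fast motion of
the nucleus makes $V$ small relative to the free Floquet operator, on the
non-zero Fourier modes, provided that energy is resolved no more finely than
$a^{-1+\delta}$ (Lemma~\ref{l-weights}). Second, there is a conjugate operator
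which, for most momenta, does not see the distance between the two lobes. Its
commutators with $V$ are small in the same sense (Lemma~\ref{l-comm}). Mourre's
differential inequality \cite{Mou,ABG} then carries the estimates to the real
axis, uniformly in $a$. We work in the Floquet formalism of Howland and Yajima
\cite{How,Yaj}, with norms similar to those of Bourgain \cite{Bou}. The passage
from a Feshbach formula to exponential decay follows a known route; see
\cite{Orth}.

The splitting of $\ph_a$ into two lobes and the law $E_a\sim a^{-2/3}$ are due to
Pont, Walet, Gavrila and McCurdy \cite{PWGM}. The golden rule for \eqref{ham} is
the first iteration in the theory of Gavrila and Kami\'nski \cite{GK}. Its
behavior for large $a$ has been studied formally in the physics literature
\cite{PG,Gav}, and we claim no novelty for the formal asymptotics. What we prove
is that they describe the true dynamics.

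On the rigorous side, resonances of the AC-Stark Hamiltonian were defined, and
analyzed for weak fields, by Yajima \cite{Yaj} and by Graffi and Yajima
\cite{GY}. M{\o}ller and Skibsted \cite{MS} proved a limiting absorption
principle and developed second order perturbation theory at a fixed field
strength. For fields of arbitrary size, complete ionization was proved by
Costin, Lebowitz and Stucchio \cite{CLS} for a $\delta$-potential on the line,
and by Costin, Lebowitz and Tanveer \cite{CLT} for hydrogen with a compactly
supported forcing. These papers do not determine the rate at high intensity.
Fring, Kostrykin and Schrader \cite{FKS1,FKS2} showed that a pulse of fixed shape
and diverging amplitude ionizes with probability tending to one, unless the
classical momentum transfer and displacement both vanish. Their result does not
conflict with ours, because it concerns an eigenstate of the field-free atom. We
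know of no earlier proof that the lifetime of a hydrogen atom diverges with the
intensity.

Our theorems concern a field of constant amplitude, in the non-relativistic
dipole model. We do not study how the state $\ph_a$ is populated while the field
is switched on.

\section{Notations and Conventions}\label{s-not}

Rescaling space and time replaces $(\omega,a,Z)$ by
$(1,a\sqrt\omega,Z/\sqrt\omega)$. We therefore assume that $\omega=1$, and in
Theorem~\ref{thm2} we allow $R\le Ca^{5/4}$. We write $\ph=\ph_a$, $E=E_a$,
$x=(x_1,x_\perp)$, $\expect{k}=(1+k^2)^{1/2}$, and
$$
  \xi=x-a\cos(t)\fe,\qquad r=|\xi|,\qquad V=-Z/r .
$$
The amplitude $a$ is always large; in particular $-1/8<E<0$. The constants
$C,c>0$ do not depend on $a$, and $f\lesssim g$ means $f\le C(\log a)^Cg$. Since
the main term in \eqref{rate} exceeds $a^{-2}$ only by a logarithm, the
difference between $\lesssim$ and $\le C$ matters. We set
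$$
  \eps=a^{-1+\delta},\qquad \kappa=a^{-\delta}.
$$
The letter $N$ stands for numerical constants that are independent of $\delta$.
We fix $\delta>0$ so small that $N\delta<10^{-4}$ for the finitely many $N$ that
occur. We also fix an even function $\chi\in C_0^\infty((-2,2))$ with
$0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The Fourier transform is unitary, and
$J_n$ denotes the Bessel function, for which
\begin{equation}\label{bessel-def}
  \frac1{2\pi}\int_0^{2\pi}e^{int-iy\cos t}\,dt=(-i)^nJ_n(y).
\end{equation}
For functions on $\R^3$ we use two norms adapted to the length $L$:
$$
  \|u\|_L=\|u\|_2+L^{3/4}\|u\|_4,\qquad
  \|u\|_{1,L}=\|u\|_2+L\|\nabla u\|_2 .
$$
By Sobolev's inequality, $\|u\|_L\le C\|u\|_{1,L}$.

Let $\T=\R/2\pi\Z$ and $\cK=L^2(\T\times\R^3,dt\,dx/2\pi)$. We expand $u\in\cK$
as $u=\sum_ne^{-int}u_n$, and we identify $L^2(\R^3)$ with the time-independent
functions. Let $\Pi$ be the projection onto them and $\Pi'=1-\Pi$. The operator
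$K_0=-i\partial_t+p^2$ multiplies $\hat u_n(k)$ by $k^2-n$. The Floquet
Hamiltonian $K$ is defined by
\begin{equation}\label{floquet}
  (e^{-i\tau K}u)(t)=U(t,t-\tau)u(t-\tau).
\end{equation}
By Kato's theorem on time-dependent Hamiltonians with constant domain, applied
to $(p+\fA(t))^2-Z/|x|$, the propagator is strongly continuous on $H^2(\R^3)$.
Hence the space $\mathcal D=C(\T;H^2)\cap C^1(\T;L^2)$ is invariant under
\eqref{floquet}. It is therefore a core for $K$, and $K=K_0+V$ on it.

On $\Pi'\cK$ we put
$$
  X=|K_0-E|+\eps,\qquad \|u\|_\pm=\|X^{\pm1/2}u\|,
$$
and we let $\cX_\pm$ be the corresponding pair of dual Hilbert spaces. The norm of
an operator from $\cX_+$ to $\cX_-$ is written $\|\cdot\|_{+-}$. Functions of
$p$, and translations in particular, commute with $X$ and $\Pi'$. Note that
\begin{equation}\label{triv}
  \|u\|_-\le\eps^{-1/2}\|u\|\le\eps^{-1}\|u\|_+ .
\end{equation}
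Finally, $V'=\Pi'V\Pi'$, $K'=K_0+V':\cX_+\to\cX_-$, and
$$
  \cZ=\{z\in\C:\ |z-E|\le1/a,\ \Ima z>0\}.
$$

\section{Commutator estimates and limiting absorption}\label{s-comm}

In this section we show that on the non-zero Fourier modes the resolvent of $K'$
may be replaced by that of $K_0$. The first lemma contains the gain due to the
motion of the nucleus.

\begin{lemma}\label{l-weights}
For all $u\in\cX_+$,
$$
  \|r^{-1/2}u\|^2\lesssim a^{-\delta/3}\|u\|_+^2,\qquad
  \|r^{-5/8}u\|^2\lesssim a^{-1/8}\|u\|_+^2 .
$$
The same bounds hold with $r$ replaced by $|\xi-y|$, for any $y\in\R^3$.
\end{lemma}

\begin{proof}
The last statement follows by translation. Let $\one_\ell$ be the indicator
function of $\{r\le\ell\}$, let $P_\mu=\Pi'\one(|K_0-E|\le\mu)$, and put
$$
  \beta(\ell,\mu)=(\ell\mu)^{-1}\|\one_\ell P_\mu\|^2 .
$$
Below, $\ell$ runs over $2^{\Z}$ and $\mu$ over $\eps,2\eps,4\eps,\dots$. We have
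$X^{-1}\le C\sum_\mu\mu^{-1}P_\mu$, and hence
$\|\one_\ell X^{-1/2}\|^2\le C\ell\sum_\mu\beta(\ell,\mu)$. For
$\theta\in\{0,1/4\}$ it follows that
\begin{equation}\label{dyadic}
  \|r^{-(1+\theta)/2}u\|^2\le C\sum_{\ell,\mu}\ell^{-\theta}\beta(\ell,\mu)\,\|u\|_+^2 .
\end{equation}

\medskip\noindent
\underline{Step 1}: $\beta(\ell,\mu)\le C\min\{\ell,(\ell\mu)^{-1}\}$.

The second bound is trivial. For the first we use
$$
  P_\mu\le Ce^{-(K_0-E)^2/\mu^2}
  =C'\mu\int e^{-\mu^2\tau^2/4}e^{-i\tau(K_0-E)}\,d\tau .
$$
The dispersive estimate for $e^{-i\tau p^2}$ does not depend on the centers of
the balls, so
$\|\one_\ell e^{-i\tau K_0}\one_\ell\|\le\min\{1,C\ell^3|\tau|^{-3/2}\}$. The
integral of the right hand side over $\tau$ is $C\ell^2$.

\medskip\noindent
\underline{Step 2}: For $\ell\ge1$,
$\beta(\ell,\mu)\le C\big(a^{-1}\min\{\ell^2,\eps^{-1}\}\big)^{1/3}$.

Choose $m\ge0$ with $m\ge1$ on the unit ball, such that $\hat m$ is bounded and
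supported in the unit ball. Then $\one_\ell\le m(\xi/\ell)$. By
\eqref{bessel-def} and Lemma~\ref{l-bessel}, the kernel of $m(\xi/\ell)$ in the
variables $(n,k)$ is bounded by
$$
  C\ell^3\,\one_{\{|k-k'|\le1/\ell\}}\,(a|k_1-k_1'|)^{-1/3}.
$$
Let $n_\mu(k)$ be the number of $n\ne0$ with $|k^2-n-E|\le\mu$, and let $B$ be
the ball of radius $1/\ell$ about $k'$. Schur's test gives
\begin{equation}\label{schur}
  \beta(\ell,\mu)\le\frac{C\ell^2}{\mu}\sup_{k':\,n_\mu(k')>0}
  \int_B n_\mu(k)\,(a|k_1-k_1'|)^{-1/3}dk .
\end{equation}
If $\mu\ge1/4$, then $n_\mu\le C\mu$, and we obtain
$\beta\le C\ell^{-2/3}a^{-1/3}$, which suffices.

If $\mu<1/4$, then $n_\mu$ is the indicator function of a set
$\Omega\subset\{|k|\ge1/2\}$, a union of spherical shells of thickness at most
$C\mu/|k|$. The ball $B$ meets at most $C|k'|$ of these shells, each in a set of
volume at most $C\ell^{-2}\mu/|k'|$. Hence
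$$
  |\Omega\cap B|\le Cv,\qquad v:=\mu\ell^{-2}.
$$
Moreover, every slice $k_1=\mathrm{const}$ of $\Omega\cap B$ has area at most
$Cs$, where $s:=\min\{\mu,\ell^{-2}\}$. The bound $C\ell^{-2}$ is clear. For the
bound $C\mu$, write the area element as $\frac12d(k_\perp^2)\,d\alpha$. On the
slice, the angle $\alpha$ lies in an interval of length $C/\expect{k'_\perp}$.
The variable $k_\perp^2$ lies in an interval of length $C\expect{k'_\perp}$, and
also in a $1$-periodic set of density $2\mu$.

We split the integral in \eqref{schur} at
$|k_1-k_1'|=v/s=\max\{\ell^{-2},\mu\}$. Both parts are at most
$Cv(av/s)^{-1/3}$. Thus $\beta\le C(a\max\{\ell^{-2},\mu\})^{-1/3}$, and the claim
follows because $\mu\ge\eps$.

\medskip\noindent
\underline{Step 3}: Summation.

For $\ell\le1$ we have $\beta(\ell,\mu)\le\ell^{-1}\beta(1,\mu)$, and so
$\beta\le C\min\{\ell,\ell^{-1}a^{-1/3}\}$. Because $\beta\le(\ell\mu)^{-1}$, the
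sum over $\mu$ costs a factor $C\log(a+1/\ell)$ when $\ell\le a^2$, and the terms
with $\ell>a^2$ add up to $\cO(1/a)$. For $\theta=0$ the largest term is
$\cO((a\eps)^{-1/3})=\cO(a^{-\delta/3})$. For $\theta=1/4$ the largest terms occur
near $\ell=a^{-1/6}$ and $\ell=\eps^{-1/2}$, and they are $\cO(a^{-1/8})$. The
lemma now follows from \eqref{dyadic}.
\end{proof}

We next define the conjugate operator. Let $v=(v_1,v_\perp)$ be the smooth
bounded vector field
$$
  v_1(k)=\chi(|k_\perp|/\kappa)\,\frac{1-\chi(8k_1)}{2k_1},\qquad
  v_\perp(k)=\big(1-\chi(|k_\perp|/\kappa)\big)\frac{k_\perp}{2k_\perp^2},
$$
and let
\begin{equation}\label{defA}
  A=\tfrac12\big(v(p)\cdot x+x\cdot v(p)\big)
   =v(p)\cdot\xi+a\cos(t)\,v_1(p)+\tfrac i2(\dive v)(p).
\end{equation}
The large factor $a$ is multiplied by $v_1$, which lives in the thin cylinder
$|k_\perp|\le2\kappa$. We have $|v_1|\le C$, $|v|\le C/\kappa$,
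$|\nabla v|\le C/\kappa^2$, and
$$
  i[K_0,A]=b(p),\qquad b(k)=2k\cdot v(k)=1-\chi(|k_\perp|/\kappa)\chi(8k_1).
$$
The flow of $v$ changes $k^2$ by at most $|s|$ in time $s$. Hence $e^{isA}$ is a
strongly continuous group on $\cX_+$ and on $\cX_-$. The trigonometric
polynomials with coefficients $\hat u_n\in C_0^\infty$ form an invariant core in
$\cX_+$, and commutators are computed as forms on this core. We set
$$
  \|f\|_*=\|f\|_-+\eps\|Af\|_- .
$$
Since $[A,m(p)]=i(v\cdot\nabla m)(p)$ and $\eps|v|\le1$,
\begin{equation}\label{mult}
  \|m(p)f\|_*\le\big(\|m\|_\infty+\|\nabla m\|_\infty\big)\|f\|_* .
\end{equation}

\begin{lemma}\label{l-comm}
For large $a$,
$$
  \|V'\|_{+-}+\eps\|[A,V']\|_{+-}+\eps^2\|[A,[A,V']]\|_{+-}\le a^{-\delta/4}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{l-weights}, $\|V'\|_{+-}\lesssim a^{-\delta/3}$. For any
multiplication operator $Y$,
$$
  [A,Y]=\sum_j[v_j(p),x_jY]+\tfrac i2\big((\dive v)Y+Y(\dive v)\big).
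$$
Hence $[A,V]$ is a finite sum of terms $V$ and $[m(p),x_jV]$, multiplied on both
sides by functions of $p$ that are bounded by $C\kappa^{-N}$. The same is true of
$[A,[A,V]]$ if we also admit the terms $[m(p),x_ix_jV]$. Here $m$ is one of the
functions $v_j$ and $v\cdot\nabla v_j$.

These functions are built from symbols of negative order in $k_1$ and in
$k_\perp/\kappa$. Such symbols have integrable, rapidly decreasing Fourier
transforms. Therefore $m(k)=\int e^{-iy\cdot k}d\nu(y)$ with a measure $\nu$
satisfying $\int\expect{y}\,d|\nu|\le C\kappa^{-N}$, and
\begin{equation}\label{transl}
  [m(p),Y]=\int(\Delta_yY)\,e^{-iy\cdot p}\,d\nu(y),\qquad
  \Delta_yY=Y(\cdot-y)-Y .
\end{equation}
Write $x_1=\xi_1+a\cos t$ and $x_\perp=\xi_\perp$. With
$\tilde r=\min\{|\xi|,|\xi-y|\}$ we have
$$
  |\Delta_yV|\le C|y|^{1/4}\tilde r^{-5/4},\qquad
  |\Delta_y(\xi_jV)|\le C\min\{1,|y|/\tilde r\},\qquad
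  |\Delta_y(\xi_i\xi_jV)|\le C|y| .
$$
From Lemma~\ref{l-weights} and \eqref{triv} we obtain
\begin{align*}
  \|\Pi'[m,x_jV]\Pi'\|_{+-}&\lesssim\kappa^{-N}\big(1+a^{1-1/8}\big),\\
  \|\Pi'[m,x_ix_jV]\Pi'\|_{+-}&\lesssim\kappa^{-N}\big(\eps^{-1}+a+a^{2-1/8}\big).
\end{align*}
Since $\eps a=a^\delta$, the second and third terms in the lemma are
$\lesssim a^{-1/8+N\delta}$.
\end{proof}

\begin{proposition}\label{p-lap}
For $z\in\cZ$ the operator $K'-z:\cX_+\to\cX_-$ has a bounded inverse $R'(z)$. If
$\|f\|_*$ and $\|g\|_*$ are finite, then the limit
$\sprod{f}{R_0^+g}:=\lim_{\eta\searrow0}\sprod{f}{(K_0-E-i\eta)^{-1}g}$ exists,
and for all $z\in\cZ$
\begin{align}
  |\sprod{f}{R'(z)g}|&\le C\|f\|_*\|g\|_*,\label{lap1}\\
  |\sprod{f}{R'(z)g}-\sprod{f}{R_0^+g}|&\le Ca^{-\delta/20}\|f\|_*\|g\|_* .\label{lap2}
\end{align}
\end{proposition}

\begin{proof}
Let $B=i[K',A]=b(p)+i[V',A]$ and $K_s=K'-is\eps B$ for $0\le s\le1$. Suppose that
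$u\in\cX_+$ and $(K_s-z)u=f$. We have
$\|u\|_+\le\sqrt2\|(K_0-E-i\eps)u\|_-$. By Lemma~\ref{l-comm}, \eqref{triv} and
$|z-E|\le\eps$, this gives
\begin{equation}\label{m1}
  \|u\|_+^2\le C\big(\|f\|_-^2+\eps\|u\|^2\big).
\end{equation}
On the support of $1-b$ we have $|k|\le1/2$, and hence $X\ge1/2$. It follows that
$\eps\sprod{u}{Bu}\ge\eps\|u\|^2-o(1)\|u\|_+^2$. Put $s'=s+\Ima z/\eps$. The
imaginary part of $\sprod{u}{f}$ yields
$s'\eps\|u\|^2\le|\sprod{u}{f}|+o(1)s\|u\|_+^2$. With \eqref{m1},
\begin{equation}\label{m2}
  \|u\|_+^2\le C\big(\|f\|_-^2+|\sprod{u}{f}|/s'\big).
\end{equation}
The same estimate holds for the adjoint. Hence $R_s=(K_s-z)^{-1}:\cX_-\to\cX_+$
exists, has norm at most $C/s'$, and is differentiable in $s\in[0,1]$.

By Lemma~\ref{l-comm}, $K_s$ has a bounded commutator with $A$, and
$\eps^2\|[B,A]\|_{+-}\le C$. Therefore $[A,R_s]=R_s[K_s,A]R_s$, and
$$
  \frac{d}{ds}R_s=i\eps R_sBR_s=-\eps[A,R_s]-is\eps^2R_s[B,A]R_s .
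$$
Let $\|f\|_*\le1$ and $\Xi(s)=\sprod{f}{R_sf}$. By \eqref{m2}, both
$\|R_sf\|_+^2$ and $\|R_s^*f\|_+^2$ are at most $C(1+|\Xi|/s)$. Hence
$|\Xi'|\le Cs^{-1/2}(1+|\Xi|)$. Since $|\Xi(1)|\le C$, Gronwall's inequality
gives
\begin{equation}\label{m3}
  |\Xi(s)|\le C,\qquad|\Xi(s)-\Xi(0)|\le Cs^{1/2}.
\end{equation}

Let $\Xi^0$ be the corresponding function with $V'$ replaced by $0$ and $z$
replaced by $z'\in\cZ$. It also satisfies \eqref{m3}. For $s>0$, the number
$\Xi^0(s)$ is continuous in $z'$ up to the real axis, so the limit defining
$R_0^+$ exists. By the resolvent identity,
$$
  |\Xi(s)-\Xi^0(s)|\le Cs^{-2}\big(a^{-\delta/4}+|z-z'|/\eps\big)
  \le Cs^{-2}a^{-\delta/4}.
$$
The choice $s=a^{-\delta/10}$ proves \eqref{lap2} for $g=f$. The general case of
\eqref{lap1} and \eqref{lap2} follows by polarization.
\end{proof}

The last lemma of this section will dispose of the error terms.

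\begin{lemma}\label{l-source}
For $u\in\cK$,
\begin{equation}\label{s1}
  \|\Pi'Vu\|_*\lesssim a^{N\delta}\big(a^{-1/16}\|r^{-3/8}u\|+a^{-1/2}\|u\|\big).
\end{equation}
If $|u(t,x)|\le\Theta(x)$ and $a$ is large, then
\begin{equation}\label{s2}
  \|\Pi'Vu\|_*\le a^{-1/3-1/50}\,\|\Theta\|_L .
\end{equation}
\end{lemma}

\begin{proof}
Write $V=-Zr^{-5/8}r^{-3/8}$. By Lemma~\ref{l-weights} and duality,
$\|\Pi'Vu\|_-\lesssim a^{-1/16}\|r^{-3/8}u\|$. This bound also covers the last two
terms of \eqref{defA}, at the cost of a factor $\eps a=a^\delta$. Since
$|\xi V|=Z$, the first term of \eqref{defA} contributes at most
$C\eps^{1/2}\kappa^{-1}\|u\|$ to $\|\Pi'Vu\|_*$. This proves \eqref{s1}.

The time average of $r^{-3/4}$ is
$$
  \frac1\pi\int_{-a}^a\frac{|x-y\fe|^{-3/4}}{\sqrt{a^2-y^2}}\,dy
  \le\frac C{\sqrt a}\sum_\pm\int_0^\infty
  \frac{\big||x\pm a\fe|-s\big|^{-3/4}}{\sqrt s}\,ds
  =\frac{C'}{\sqrt a}\sum_\pm|x\pm a\fe|^{-1/4}.
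$$
Using H\"older's inequality on the balls $|x\pm a\fe|\le L$, we find
$\|r^{-3/8}u\|\le Ca^{-1/4}L^{-1/8}\|\Theta\|_L$. Now \eqref{s2} follows from
\eqref{s1}, because $\frac1{16}+\frac14+\frac1{24}=\frac13+\frac1{48}$.
\end{proof}

\section{Proof of the decay law}

\subsection{A reduction formula}

The emission of the electron is described by the vector
$$
  g:=(1-\chi_0)\Pi'V\ph^\flat,\qquad\text{where}\quad
  \chi_0=\chi(4|p|),\quad\ph^\flat=\chi(16|p|)\ph .
$$
By \eqref{bessel-def}, for $n\neq0$,
\begin{equation}\label{ghat}
  \hat g_n(k)=-\frac{(-i)^nZ}{2\pi^2}\big(1-\chi(4|k|)\big)
  \int\frac{J_n(aq_1)}{q^2}\,\widehat{\ph^\flat}(k')\,dk',\qquad q=k-k' .
\end{equation}
Only $|k|\ge1/4$ and $|k'|\le1/8$ occur here, so $|q|$ is comparable to
$\expect{k}$.

\begin{lemma}\label{l-g}
$\|g\|_*\lesssim a^{-1}$.
\end{lemma}

\begin{proof}
In momentum space $A=iv\cdot\nabla_k+\frac i2\dive v$. We apply $\eps A$ to
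\eqref{ghat}. If the derivative falls on the Bessel function, we obtain
$\frac i2\eps a\,v_1(k)(J_{n-1}-J_{n+1})$, which is supported in
$$
  \Omega=\{|k|\ge1/4,\ |k_\perp|\le2\kappa\}.
$$
All other terms obey the same bound as the integrand in \eqref{ghat}. We have
$\eps a\kappa=1$, and $\|\hat\ph\|_1\le Ca^{-1/2}$ by Proposition~\ref{pA}(d). By
Minkowski's inequality it therefore suffices to show that
\begin{equation}\label{S-int}
  \int\expect{k}^{-4}S(k)\,dk\lesssim a^{-1},\qquad
  \int_\Omega\expect{k}^{-4}S(k)\,dk\lesssim\kappa^2a^{-1},
\end{equation}
uniformly for $|k'|\le1/8$ and $j\in\{0,\pm1\}$, where
$$
  S(k)=\sum_{n}\frac{J_{n+j}(y)^2}{|k^2-n-E|+\eps},\qquad y=a|k_1-k_1'| .
$$

Let $d(k)=\operatorname{dist}(k^2-E,\Z)+\eps$. Since $\sum_nJ_n^2=1$, we have
$S\le1/d$. Suppose that $y\ge10\expect{k}^2$. For $|n|\le y/3$ we have
$J_{n+j}^2\le C/y$ by Lemma~\ref{l-bessel}, and for $|n|>y/3$ the denominator is
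at least $y/5$. So in all cases
$$
  S(k)\le\frac{C\log(2+y)}{d(k)}\,\frac{\expect{k}^2}{\expect{k}^2+y}.
$$
The integral of $1/d$ over a unit interval of the variable $k^2$ is at most
$C\log a$. Integrating first over $k_\perp$, we bound the first integral in
\eqref{S-int} by
$$
  C\log a\int\frac{\log^2(2+y)}{1+k_1^2+y}\,dk_1\lesssim a^{-1}.
$$
On $\Omega$ we have $|k_1|\ge1/5$ and $y\ge ca|k_1|$. There the integral over
$k_1$ is $\lesssim a^{-1}$ for each $k_\perp$, and the second bound follows.
\end{proof}

We can now reduce the resolvent of $K$ on $\ph$ to the number
$$
  \gamma:=\Ima\sprod{g}{R_0^+g}.
$$

\begin{theorem}\label{t-red}
There is a real number $\lambda_a=E+\cO(a^{-4/3})$ with the following property.
For each $z\in\cZ$ there are $D(z)\in\C$ and a vector $u(z)$ in the domain of $K$
such that $(K-z)u(z)=D(z)\ph$ and, uniformly in $z$,
\begin{equation}\label{D}
  D(z)=\lambda_a-i\gamma-z+\cO(a^{-2}).
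\end{equation}
Moreover $u(z)=\ph+u_1-R'(z)F$, where
\begin{equation}\label{u}
  \sprod{\ph}{u_1}=0,\qquad\|u_1\|\le Ca^{-2/3},\qquad
  \|F-g\|_*\le Ca^{-1-1/50}.
\end{equation}
\end{theorem}

\begin{proof}
Let $f=\Pi'V\ph$. We first remove the part of $f$ with small momentum, which is
large but not resonant.

\medskip\noindent
\underline{Step 1}: Decomposition of $R'(z)f$.

For $|z|\le1/4$ put $w(z)=(K_0-z)^{-1}\chi_0f$. Then
$$
  w(z)(t)=\frac1{2\pi}\int_\T\Lambda(t-t',p)V(t')\ph\,dt',\qquad
  \Lambda(\tau,k)=\chi(4|k|)\sum_{n\ne0}\frac{e^{-in\tau}}{k^2-z-n}.
$$
Here $|k^2-z|\le1/2$, and $\sum_{n\ne0}e^{-in\tau}/n$ is a bounded function.
Hence $\Lambda$ and all its $k$-derivatives are bounded, uniformly in $\tau$ and
$z$. The eigenvalue equation gives
$$
  \ph-\ph^\flat=-\big(1-\chi(16|p|)\big)(p^2-E)^{-1}\bV\ph .
$$
Since $V\ph$ has a fixed sign, there is a function $\Phi\ge0$ with
$\|\Phi\|_1\le C$ such that
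\begin{equation}\label{Theta}
  |w(z)(t,x)|+|(\ph-\ph^\flat)(x)|\le\Theta(x):=(\Phi*|\bV\ph|)(x).
\end{equation}
By Proposition~\ref{pA}(c), $\|\Theta\|_L\le CL^{-2}$. Now
$f=(K'-z)w(z)+F_0(z)$, where
$$
  F_0(z):=(1-\chi_0)f-V'w(z)=g+(1-\chi_0)\Pi'V(\ph-\ph^\flat)-V'w(z).
$$
From \eqref{mult}, \eqref{s2} and \eqref{Theta} we obtain
\begin{equation}\label{F0}
  \|F_0(z)-g\|_*\le Ca^{-1-1/50}.
\end{equation}
For $z\in\cZ$ we thus have
\begin{equation}\label{Rf}
  R'(z)f=w(z)+R'(z)F_0(z),\qquad R'(z)^*f=w(\bar z)+R'(z)^*F_0(\bar z).
\end{equation}

\medskip\noindent
\underline{Step 2}: The second order term.

By \eqref{Rf},
$$
  \sprod{f}{R'(z)f}=\sigma(z)-\sprod{w(\bar z)}{Vw(z)}
  +\sprod{F_0(\bar z)}{R'(z)F_0(z)},
$$
where $\sigma(z)=\sprod{f}{(K_0-z)^{-1}\chi_0(2-\chi_0)f}$. The function $\sigma$
is analytic for $|z|\le1/4$ and real for real $z$. By the argument that gave
\eqref{Theta}, it is bounded by $C\|\bV\ph\|^2\le CL^{-4}$. Hence
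$\sigma(z)=\sigma(E)+\cO(a^{-7/3})$ on $\cZ$. The second term is at most
$\int|\bV|\Theta^2\le CL^{-6}=\cO(a^{-2})$, by Proposition~\ref{pA}(c). The third
term equals $\sprod{g}{R_0^+g}+o(a^{-2})$, by \eqref{F0}, Lemma~\ref{l-g} and
Proposition~\ref{p-lap}. With
$\lambda_a:=E-\sigma(E)-\Rea\sprod{g}{R_0^+g}$ we obtain
\begin{equation}\label{Sigma}
  E-\sprod{f}{R'(z)f}=\lambda_a-i\gamma+\cO(a^{-2}).
\end{equation}

\medskip\noindent
\underline{Step 3}: The zero Fourier mode.

Define a form $T$ on $H^1(\R^3)$ by
$\sprod{h'}{Th}=\sprod{\Pi'Vh'}{R'(z)\Pi'Vh}$. By \eqref{lap1} and \eqref{s2},
$$
  |\sprod{h'}{Th}|\le Ca^{-1/25}L^{-2}\|h'\|_{1,L}\|h\|_{1,L}.
$$
If one argument is $\ph$, then \eqref{Rf} gives the better bound
\begin{equation}\label{Tphi}
  |\sprod{h}{T\ph}|+|\sprod{\ph}{Th}|
  \le2\int|\bV||h|\Theta+Ca^{-1/3-1/50}\|h\|_{1,L}\big(\|g\|_*+a^{-1}\big)
  \le CL^{-4}\|h\|_{1,L}.
\end{equation}
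The map $u(t,x)\mapsto u(t+\pi,-x)$ commutes with $K_0$, $V$ and $\Pi$. Therefore
$T$ does not couple even functions to odd ones.

Let $Q$ be the projection onto the even functions orthogonal to $\ph$. By
Proposition~\ref{pA}(b), the real part of the form $H_a-z-T$ is at least
$cL^{-2}\|\cdot\|_{1,L}^2$ on the range of $Q$. By the Lax--Milgram theorem and
\eqref{Tphi}, there is $h=Qh\in H^1$ with
$$
  Q(H_a-z-T)h=QT\ph,\qquad\|h\|_{1,L}\le CL^{-2}.
$$
Then $(H_a-z-T)(\ph+h)=D(z)\ph$, where
$$
  D(z)=E-z-\sprod{f}{R'(z)f}-\sprod{\ph}{Th}.
$$
The last term is $\cO(L^{-6})$ by \eqref{Tphi}, so \eqref{D} follows from
\eqref{Sigma}.

Put $u(z)=\ph+h-R'(z)\Pi'V(\ph+h)$. Its $\Pi$ and $\Pi'$ components show that
$(K_0+V-z)u(z)=D(z)\ph$ when tested against $\mathcal D$. Since $\mathcal D$ is a
core, $u(z)$ lies in the domain of $K$. Finally, \eqref{u} holds with
$u_1=h-w(z)$ and $F=F_0(z)+\Pi'Vh$, by \eqref{s2} and \eqref{F0}.
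\end{proof}

\subsection{Evaluation of the golden rule}

For $n\ge1$ let $k_n=\sqrt{n+E}$. We parametrize the sphere $|k|=k_n$ by $k_1$ and
the azimuth $\alpha$, and we set
$$
  \gamma_n=\frac\pi2\int_{-k_n}^{k_n}dk_1\int_0^{2\pi}d\alpha\,|\hat g_n(k)|^2 .
$$
For fixed $a$, the functions $\hat g_n$ are continuous and bounded by
$C\expect{k}^{-2}$, uniformly in $n$. So the spectral measure of $K_0$ for $g$ has
a continuous density near $E$, and
\begin{equation}\label{golden}
  \Ima\sprod{G(p^2)g}{R_0^+g}=\sum_{n\ge1}G(n+E)\,\gamma_n
\end{equation}
for $G=1$ and for real $G\in C_0^\infty$. In particular $\gamma=\sum_n\gamma_n$.

\begin{proposition}\label{p-golden}
We have $\gamma_n\le Cn^{-2}a^{-2}\log(an)$ for all $n\ge1$, and for each fixed
$n$
$$
  \gamma_n=\frac{Z^4\phi(0)^2}{3\pi^2n^2}\,\frac{\log a}{a^2}\,\big(1+o(1)\big).
$$
Consequently, $\Gamma_a:=2\gamma$ satisfies \eqref{rate}, and
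$\gamma_n/\gamma\to6/(\pi n)^2$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l-bessel},
$\int_{|q_1|\le k_n+1}J_n(aq_1)^2dq_1\le Ca^{-1}\log(an)$. The first claim follows
from \eqref{ghat}, Minkowski's inequality and $\|\hat\ph\|_1\le Ca^{-1/2}$. The
last two claims follow from the first two by dominated convergence.

Now fix $n$. On the sphere we have $|q^{-2}-k_n^{-2}|\le C|k'|^{1/4}$. By the
estimate just used and Proposition~\ref{pA}(d), replacing $q^{-2}$ by $k_n^{-2}$
in \eqref{ghat} changes $\sqrt{\gamma_n}$ by at most
$CL^{-1/4}a^{-1}\sqrt{\log a}$. After this replacement, $\gamma_n$ becomes
\begin{equation}\label{gtilde}
  \frac{2\pi Z^2}{k_n^4}\int_{-k_n}^{k_n}|c_n(k_1)|^2dk_1,\qquad
  c_n(k_1)=\frac1{2\pi}\int_\T e^{int-ik_1a\cos t}\ph^\flat(a\cos(t)\fe)\,dt .
\end{equation}
Substituting $y=a\cos t$, we find $c_n(k_1)=\int e^{-ik_1y}h(y)\,dy$ with
$$
  h(y)=\frac{T_n(y/a)\,\ph^\flat(y\fe)}{\pi\sqrt{a^2-y^2}}\,\one_{\{|y|<a\}},
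$$
where $T_n$ is the Chebyshev polynomial. By Proposition~\ref{pA}(d),
\begin{equation}\label{flat}
  |\ph^\flat|\le CL^{-3/2},\qquad
  |\ph^\flat-\ph|+|\nabla\ph^\flat|\le CL^{-7/4},\qquad
  |\ph^\flat(x)-\ph^\flat(x')|\le CL^{-7/4}|x-x'|^{1/4}.
\end{equation}

Write $h=h_0+h_1$ with $h_0(y)=\chi(a-|y|)h(y)$. From \eqref{flat} we get
$\|h_0\|_1\le C/a$ and $\|h_1'\|_2\le C/a$. So the contribution of $h_0$ to $c_n$
has norm $\cO(1/a)$ in $L^2(-k_n,k_n)$. The contribution of $h_1$ has norm
$\cO(1/a)$ in $L^2(\{|k_1|>k_n\})$. By Plancherel's theorem,
\begin{equation}\label{planch}
  \Big(\int_{-k_n}^{k_n}|c_n|^2dk_1\Big)^{1/2}=\sqrt{2\pi}\,\|h_1\|_2+\cO(1/a).
\end{equation}
Since $\ph^\flat$ is real and even,
$$
  2\pi\|h_1\|_2^2=\frac4\pi\int_0^a
  \frac{(1-\chi(s))^2\,T_n(1-s/a)^2\,\ph^\flat((a-s)\fe)^2}{s(2a-s)}\,ds .
$$
The region $s\ge L$ contributes $\cO(a^{-2})$, by the second bound in
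Proposition~\ref{pA}(d). For $s\le L$ we use $T_n(1-s/a)=1+\cO(s/a)$ and
\eqref{flat}. The result is
$$
  2\pi\|h_1\|_2^2=\frac{2\ph(a\fe)^2}{\pi a}\log L+\cO(a^{-2}).
$$
By Proposition~\ref{pA}(a), $\ph(a\fe)^2=(1+o(1))Z^2\phi(0)^2/(4\pi^2a)$. Also
$\log L=\frac13\log a+\cO(1)$. Inserting this into \eqref{planch} and
\eqref{gtilde} proves the second claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

Let $z_a=\lambda_a-i\gamma$. For $z\in\cZ$ we have
$|z_a-z|\ge\gamma\ge ca^{-2}\log a$. Hence \eqref{D} shows that
\begin{equation}\label{D2}
  D(z)=(z_a-z)\big(1+\cO(1/\log a)\big).
\end{equation}
In particular $D(z)\ne0$. By Theorem~\ref{t-red},
$\sprod{\ph}{(K-z)^{-1}\ph}=1/D(z)$, and
$$
  \frac1{D(z)}=\frac1{z_a-z}+\cO\Big(\frac{a^{-2}}{|z_a-z|^2}\Big).
$$

Let $\mu$ be the spectral measure of $K$ for $\ph$, and let
$J=[E-\frac1{2a},E+\frac1{2a}]$. The last formula shows that $\mu$ is absolutely
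continuous near $J$. Its density differs from the Cauchy density
$\frac1\pi\Ima(z_a-\lambda)^{-1}$ by at most $Ca^{-2}/\gamma\le C/\log a$ in
$L^1(J)$. The Cauchy distribution gives mass $\cO(a\gamma)$ to the complement of
$J$. Since both are probability measures,
\begin{equation}\label{outside}
  \mu(\R\setminus J)\le C/\log a,
\end{equation}
and their total variation distance is $\cO(1/\log a)$. Taking Fourier transforms,
\begin{equation}\label{Kdecay}
  \sup_{\tau\ge0}\big|\sprod{\ph}{e^{-i\tau K}\ph}-e^{-iz_a\tau}\big|\le C/\log a .
\end{equation}

It remains to remove the average over the initial time that is contained in
\eqref{floquet}. By Hardy's inequality and Proposition~\ref{pA}(c),
$\|H(t)\ph\|\le C/L$. Hence $\|U(t,s)\ph-\ph\|\le C/L$ for $|t-s|\le2\pi$. It
follows that
\begin{equation}\label{compare}
  \big\|(e^{-i\tau K}\ph)(t_0+s)-\psi_s\big\|\le C/L
  \qquad\text{for}\quad\tau\le s\le\tau+2\pi,
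\end{equation}
and that $|\sprod{\ph}{\psi_s-\psi_\tau}|\le C/L$ for the same $s$. Averaging over
$s$, we obtain \eqref{decay} from \eqref{Kdecay}. The formula \eqref{rate} was
proved in Proposition~\ref{p-golden}. \qed

\section{Space-Time Analysis of the Ionization Process}

We now use the information on the vector $u(z)$ in Theorem~\ref{t-red}. By
Lemma~\ref{l-g} and \eqref{u}, $\|F\|_*\lesssim a^{-1}$.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm2}}]
Let $\chi_R=\one_{\{|x|\le R\}}$. For $h\in\cK$, \eqref{triv} and \eqref{defA}
give
$$
  \|\Pi'\chi_Rh\|_*\le C\eps^{-1/2}(1+\eps R/\kappa)\|h\|\le Ca^{3/4+2\delta}\|h\| .
$$
By \eqref{lap1} it follows that $\|\chi_RR'(z)F\|\lesssim a^{-1/4+2\delta}$. Let
$P=1-|\ph\rangle\langle\ph|$, an operator on $\cK$. From Theorem~\ref{t-red} and
\eqref{D2} we obtain
$$
  \|\chi_RP(K-z)^{-1}\ph\|\le a^{-1/5}\,|z_a-z|^{-1},\qquad z\in\cZ .
$$
The same bound holds for $(K-\bar z)^{-1}$, because the time reversal
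$u(t,x)\mapsto\overline{u(-t,x)}$ commutes with $K$ and $\chi_R$ and fixes $\ph$.
By Stone's formula,
$$
  \|\chi_RPe^{-i\tau K}\one_J(K)\ph\|
  \le Ca^{-1/5}\int_J\frac{d\lambda}{|z_a-\lambda|}\lesssim a^{-1/5}
$$
for all $\tau$. Together with \eqref{outside} and \eqref{Kdecay}, this shows that
$$
  \sup_{\tau\ge0}\big\|\chi_R\big(e^{-i\tau K}\ph-e^{-iz_a\tau}\ph\big)\big\|\to0 .
$$
By Proposition~\ref{pA}(a), $\|\chi_R\ph\|\to1$. The theorem now follows from
\eqref{compare}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm3}}]
We may assume that $G$ is real, and we write $G$ for $G(p^2)$. By \eqref{compare}
and Plancherel's theorem, the Abel mean in the theorem equals
\begin{equation}\label{abel}
  \frac\eta\pi\int_\R\sprod{(K-z)^{-1}\ph}{G(K-z)^{-1}\ph}\,d\lambda
  +\cO(\eta)+\cO(1/L),\qquad z=\lambda+i\eta .
\end{equation}
By \eqref{outside}, the region $\lambda\notin J$ contributes $\cO(1/\log a)$ in the
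limit $\eta\to0$.

For $\lambda\in J$ we have $(K-z)^{-1}\ph=(\ph+u_1-u')/D(z)$ with $u'=R'(z)F$.
Here $|D(z)|\ge\gamma/2$, and $\eta\|u'\|^2=\Ima\sprod{F}{u'}$ is bounded by
\eqref{lap1}. So the terms containing $\ph+u_1$ vanish as $\eta\to0$ with $a$
fixed. Taking the imaginary part of $\sprod{Gu'}{(K'-z)u'}=\sprod{Gu'}{F}$ gives
\begin{equation}\label{flux}
  \eta\sprod{u'}{Gu'}=\Ima\sprod{GF}{u'}+\frac1{2i}\sprod{u'}{[G,V]u'} .
\end{equation}
By \eqref{mult}, \eqref{lap2}, \eqref{u} and \eqref{golden}, the first term on the
right is $\sum_nG(n+E)\gamma_n+o(a^{-2})$.

For the second term we use \eqref{transl}, where $\nu$ now has a Schwartz density.
Let $m=r^{-5/8}\expect{r}^{-3/8}$ and $m_y=m(\cdot-y)$. Then
$|\Delta_yV|\le C\expect{y}(m^2+m_y^2)$. Since $rm\le1$ and $r^{5/8}m\le1$, we may
apply \eqref{s1} to $rmh$ and use \eqref{mult} for the translation. This gives
$$
  \|\Pi'm_yh\|_*\lesssim\expect{y}a^{-1/16+N\delta}\|h\|,\qquad h\in\cK .
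$$
By \eqref{lap1}, $\|m_yu'\|\lesssim\expect{y}a^{-1-1/16+N\delta}$. Hence the second
term in \eqref{flux} is $o(a^{-2})$.

Finally, \eqref{D2} gives $\frac1\pi\int_J|D(z)|^{-2}d\lambda=(1+o(1))/\gamma$ for
small $\eta$. Thus, as $\eta\to0$, every limit point of \eqref{abel} equals
$\sum_nG(n+E)\gamma_n/\gamma+o(1)$. Proposition~\ref{p-golden} completes the proof.
\end{proof}

\appendix
\section{Uniform estimates}

This appendix contains the facts about $H_a$ and about Bessel functions that were
used above.

The potential $W$ in \eqref{limit} is positive and homogeneous of degree $-1/2$.
On the unit sphere its only singularity is a logarithmic one at $\fe$. Hence
\begin{equation}\label{Wclass}
  W\one_{\{|y|\le1\}}\in L^4,\qquad W\one_{\{|y|>1\}}\in L^7 .
\end{equation}
It follows that $\fh$ is self-adjoint on $H^2$ with essential spectrum
$[0,\infty)$. Since $W\ge c|y|^{-1/2}$, the bottom of the spectrum is an
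eigenvalue $e_0<0$. By the Perron--Frobenius argument and Harnack's inequality
\cite{Sim}, it is simple, and its eigenfunction $\phi$ is continuous and
everywhere positive.

\begin{proposition}\label{pA}
For large $a$, the bottom of the spectrum of $H_a$ is a simple eigenvalue $E$ with
a positive even eigenfunction $\ph$, and the following hold.
\begin{itemize}
\item[(a)] $L^2E\to e_0$, $L^3\ph(a\fe)^2\to\frac12\phi(0)^2$, and
$\|\one_{\{|x|>2a\}}\ph\|\to0$.
\item[(b)] $\sprod{h}{(H_a-E)h}\ge cL^{-2}\|h\|_{1,L}^2$ for all even $h\in H^1$
orthogonal to $\ph$.
\item[(c)] $\|p^2\ph\|+\|\bV\ph\|_L\le CL^{-2}$, and
$\int|\bV||h||h'|\le CL^{-2}\|h\|_L\|h'\|_L$ for all $h,h'$.
\item[(d)] $\int(1+|Lk|^{1/4})|\hat\ph(k)|\,dk\le CL^{-3/2}$ and
$\int_\R\ph^\flat(y\fe)^2dy\le CL^{-2}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\rho=a/L$. The dilation $x=Ly$ turns $L^2H_a$ into
$$
  \fh_\rho=-\Delta-W_\rho,\qquad
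  W_\rho(y)=\int_{-\rho}^\rho\Big(\frac1{\rho+s}+\frac1{\rho-s}\Big)^{1/2}
  \frac{ds}{|y-s\fe|}.
$$
Clearly,
\begin{equation}\label{sandwich}
  \int_0^{2\rho}\frac{ds}{\sqrt s\,|y+\rho\fe-s\fe|}\le W_\rho(y)
  \le W(\rho\fe+y)+W(\rho\fe-y).
\end{equation}
The lower bound and the trial function $\phi(\cdot+\rho\fe)$ show that
$\limsup\inf\sigma(\fh_\rho)\le e_0$. So for large $\rho$ the operator $\fh_\rho$
has a unique normalized positive ground state $\phi_\rho$, which is even. Of
course $\ph(x)=L^{-3/2}\phi_\rho(x/L)$.

By \eqref{Wclass} and the upper bound in \eqref{sandwich}, $W_\rho$ is bounded in
$L^4+L^7$. It is therefore infinitesimally $\Delta$-bounded, uniformly in $\rho$,
and $\|\phi_\rho\|_{H^2}\le C$. Part (c) follows from the inequalities of H\"older
and Sobolev by scaling. The first bound in (d) follows from the Cauchy--Schwarz
inequality. The second follows from the continuity of the restriction of
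$H^2(\R^3)$ to a line.

Choose a smooth function $j\ge0$, supported in $\{y_1\le\rho/2\}$, with
$j(y)^2+j(-y)^2=1$ and $|\nabla j|\le C/\rho$. The map
$\mathcal Jh=\sqrt2\,(jh)(\cdot-\rho\fe)$ is an isometry from the even functions
into $L^2$. On the support of $j$, the function $W(\rho\fe-y)$ tends to zero in
$L^7$. The IMS localization formula and \eqref{sandwich} therefore give, for even
$h$,
\begin{equation}\label{ims}
  \sprod{h}{\fh_\rho h}\ge(1-o(1))\sprod{\mathcal Jh}{\fh\,\mathcal Jh}-o(1)\|h\|^2 .
\end{equation}
By the min-max principle, $L^2E\to e_0$, and the remaining spectrum of $\fh_\rho$
on even functions stays at a positive distance from $e_0$. Together with the
uniform form bound on $W_\rho$, this proves (b).

By \eqref{ims}, $\mathcal J\phi_\rho$ is a non-negative minimizing family for
$\fh$, so it converges to $\phi$ in $L^2$. It is bounded in $H^2$, and hence
converges uniformly. Evaluation at $0$ gives
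$\sqrt2\,\phi_\rho(-\rho\fe)\to\phi(0)$. The convergence in $L^2$ shows that the
mass of $\phi_\rho$ outside the balls $|y\pm\rho\fe|\le\rho$ tends to zero. This
proves (a).
\end{proof}

\begin{lemma}\label{l-bessel}
Uniformly in $n\in\Z$ we have $|J_n(y)|\le C|y|^{-1/3}$ for all $y\neq0$, and
$|J_n(y)|\le C|y|^{-1/2}$ for $|y|\ge2|n|$. Moreover,
$\int_{-Y}^YJ_n(y)^2dy\le C\log(2+Y)$.
\end{lemma}

\begin{proof}
Apply van der Corput's lemma to \eqref{bessel-def}. At each $t$, the second or the
third derivative of the phase has modulus at least $|y|/2$. If $|y|\ge2|n|$, then
the first or the second derivative has modulus at least $|y|/4$. This gives the
two pointwise bounds. The integral bound follows from the second of them, from
$|J_n|\le1$, and from $\int_0^\infty J_n(y)^2\,dy/y=1/(2|n|)$ for $n\ne0$, which
implies $\int_0^{2|n|}J_n^2\le1$.
\end{proof}

\end{document}
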